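\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\ext}{{\R^3\backslash\K}}
\newcommand{\e}{\varepsilon}
\newcommand{\cd}{\,\cdot\,}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[Multiple speed wave and Klein-Gordon systems]
{Global existence for multiple speed systems of wave and Klein-Gordon
equations in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns small solutions of quadratic quasilinear systems which couple wave and Klein-Gordon equations in three space dimensions. Each component has its own speed and its own mass, and no relation among these numbers is assumed. We prove global existence, in Minkowski space and outside a star-shaped obstacle, when the null condition holds among the massless components that share a speed. The only vector fields that we use are translations and spatial rotations.

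Three special cases have a long history. If all the masses vanish, global existence under the null condition is due to Christodoulou \cite{Ch} and Klainerman \cite{K2} for one speed, and to Yokoyama \cite{Y} and Sideris and Tu \cite{ST} for several. Obstacles were treated in \cite{KSS1}, \cite{MS1} and \cite{MNS}. If all the speeds are equal, one can use Lorentz invariance. Systems of wave and Klein-Gordon equations were handled in this way by Georgiev \cite{Geo}, Katayama \cite{Ka}, and LeFloch and Ma \cite{LM}. If all the masses are positive, the first results are those of Klainerman \cite{K1} and Shatah \cite{Sh} for one speed. Germain \cite{Ger} observed that distinct speeds create space-time resonances, and treated generic semilinear systems with equal masses. Ionescu and Pausader \cite{IP} treated quasilinear systems under nondegeneracy conditions on the masses and speeds, and Deng \cite{De} removed these conditions. The last three papers rely on Fourier analysis in all of $\R^3$.

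When zero masses, positive masses and different speeds all occur, there is neither scaling nor Lorentz invariance. Particular semilinear models have been studied, notably the Klein-Gordon-Zakharov system \cite{OTT}, \cite{GNW}. To our knowledge the general problem has remained open even without an obstacle.

Our starting point is the method by which Keel, Smith and Sogge \cite{KSS2}, \cite{KSS3} proved almost global existence for wave equations. They pair the $O(|x|^{-1})$ decay supplied by rotations with a space-time $L^2$ estimate with weight $\jx^{-1/2}$. This controls quadratic terms up to a logarithmic loss, and we shall see that a version of it does so for any masses and speeds. The new step is to recover the logarithms. At times $t\approx S$ we write $u=y+z$, where $y$ is the part of the solution generated before time $S^\theta$, and $\theta$ is small. The wave $y$ comes from a well localized source, so products involving it gain a power of $S$. The part $z$ is assumed to be smaller than a high negative power of $\log S$. Since $\log S^\theta\approx\log S$, products of $z$ with itself improve on this assumption. We never have to classify the space-time resonances.

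Let us now formulate the problem. We fix $c_I>0$ and $m_I\ge0$ for $1\le I\le d$. For $u=(u^1,\dots,u^d)$ we set
$$
(Pu)^I=P_Iu^I=(\partial_t^2-c_I^2\Delta+m_I^2)u^I,\qquad
Du^I=(m_Iu^I,\partial_tu^I,\nabla_xu^I).
$$
Thus $Du$ contains the undifferentiated $u^I$ exactly when $m_I>0$. By a star-shaped obstacle we mean a set $\K=\{r\omega: 0\le r\le\phi(\omega)\}$, with $\phi$ smooth and positive on $S^2$. We consider
\begin{equation}\label{eq}
\begin{cases}
Pu=Q(u,u),\quad (t,x)\in\R_+\times\ext,\\
u|_{\partial\K}=0,\\
u(0,\cd)=f,\quad\partial_tu(0,\cd)=g.
\end{cases}
\end{equation}
Here, with $\partial_0=\partial_t$,
\begin{equation}\label{Q}
Q^I(v,w)=B^I(Dv,Dw)+\sum_{K=1}^d\sum_{k,l=0}^3\gamma^{IK,kl}(Dv)\,\partial_k\partial_lw^K,
\end{equation}
where the $B^I$ are bilinear and the $\gamma^{IK,kl}$ are linear, with real constant coefficients. For the energy estimates we need the symmetry conditions
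\begin{equation}\label{symm}
\gamma^{IK,kl}=\gamma^{KI,kl}=\gamma^{IK,lk}.
\end{equation}

We write $I\sim J$ if $m_I=m_J=0$ and $c_I=c_J$. If $I\sim J\sim K$, the part of $Q^I(v,w)$ which involves $v^J$ and $w^K$ has the form
$$
\sum a^{kl}\partial_kv^J\partial_lw^K+\sum b^{ikl}\partial_iv^J\partial_k\partial_lw^K.
$$
The \emph{null condition} is the requirement that, for each such triple,
\begin{equation}\label{null}
\sum a^{kl}\xi_k\xi_l=\sum b^{ikl}\xi_i\xi_k\xi_l=0
\quad\text{whenever }\ \xi_0^2=c_I^2(\xi_1^2+\xi_2^2+\xi_3^2).
\end{equation}
Nothing is required of the other triples. As usual, we say that the data satisfy the compatibility conditions to infinite order if all the functions $\partial_t^ku(0,\cd)$, computed formally from \eqref{eq}, vanish on $\partial\K$.

\begin{theorem}\label{main}
Let $\K$ be a star-shaped obstacle, let $c_I>0$ and $m_I\ge0$ be arbitrary, and let $Q$ satisfy \eqref{Q}--\eqref{null}. For each $R_0$ there are $\e_0,C>0$ with the following property. Suppose that $f,g$ are smooth up to the boundary, vanish for $|x|>R_0$, satisfy the compatibility conditions to infinite order, and obey
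$$
\|f\|_{H^{102}(\ext)}+\|g\|_{H^{101}(\ext)}\le\e\le\e_0 .
$$
Then \eqref{eq} has a unique solution $u\in C^\infty([0,\infty)\times\ext)$. Moreover, there is a finite energy solution $u_+$ of the linear Dirichlet problem $Pu_+=0$ such that, for all $t\ge0$,
\begin{equation}\label{concl}
\sum_{|\alpha|\le70}\|\partial^\alpha Du(t,\cd)\|_2
+\bigl(\log(2+t)\bigr)^{34}\|D(u-u_+)(t,\cd)\|_2\le C\e .
\end{equation}
\end{theorem}

We allow $\K$ to be empty throughout, so the same proof gives

\begin{theorem}\label{mink}
Theorem \ref{main} also holds for the Cauchy problem on $\R_+\times\R^3$, with data in $C_0^\infty(\R^3)$.
\end{theorem}

John's examples \cite{J} show that \eqref{null} cannot simply be omitted. For compactly supported data, Theorem \ref{mink} includes the global existence statements of \cite{IP} and \cite{De}, and Theorem \ref{main} extends them to exterior domains. On the other hand, we do not obtain the integrable pointwise decay of \cite{IP}, and we do not allow the undifferentiated massless components that are admitted in \cite{Ka}. We have made no effort to economize on derivatives.

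The plan of the paper is as follows. In \S2 we prove weighted space-time estimates in Minkowski space for all $m\ge0$. In \S3 we give the estimates that produce a gain of a power of $t$. The linear estimates are carried over to the exterior of $\K$ in \S4, and energy estimates for variable coefficients are proved in \S5. In \S6 we set up the continuity argument and estimate the products involving $y$. We close the argument in \S7.

\section{Weighted space-time estimates in Minkowski space}

Let $\partial=(\partial_t,\nabla_x)$, $v'=\partial v$ and $v''=\partial^2v$. We write $\{\Omega\}=\{x_k\partial_l-x_l\partial_k\}_{1\le k<l\le3}$, $\Delta_\omega=\sum\Omega^2$ and $\{Z\}=\{\partial,\Omega\}$. The fields $Z$ commute with each $P_I$. Implicit constants may depend on $\K$, $Q$, $R_0$, the speeds, the masses and the number of derivatives. We always take $T\ge2$ and set $\ell(T)=\log(e+T)$.

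In \S\S2--4, $P=\partial_t^2-c^2\Delta+m^2$ is one of the scalar operators $P_I$, and $Dv=(mv,v')$. We use the pointwise quantities
$$
|v|_n=\sum_{|\alpha|\le n}\bigl(|DZ^\alpha v|+\jx^{-1}|Z^\alpha v|\bigr),\qquad
|v|_n^*=|v|_n+\sum_{|\alpha|\le n}|(Z^\alpha v)''|\lesssim|v|_{n+1},
$$
and the norms
\begin{gather*}
\|v\|_T=\|\jx^{-1/2}v\|_{L^2_{t,x}(0\le t\le T)},\qquad
[v]_T=\sup_x\,\jx\,\|v(\cd,x)\|_{L^2(0,T)},\\
X_n(v;T)=\sup_{t\le T}\bigl\|\,|v|_n(t,\cd)\bigr\|_2
+\bigl\|\,|v|_n\bigr\|_T+\bigl[\,|v|_{n-6}\bigr]_T,\qquad n\ge6 .
\end{gather*}
Here $x$ ranges over $\R^3$ or $\ext$ according to the context, and $\|\cd\|_2$ is always the spatial $L^2$ norm. For vector-valued functions we sum over the components. The weighted Sobolev inequality on dyadic shells (see \cite[\S3]{KSS3}) gives
\begin{equation}\label{sob}
\jx|h(x)|\lesssim\sum_{|\alpha|+|\beta|\le2}\|\Omega^\alpha\partial_x^\beta h\|_2,
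\qquad
\jx\,|v|_n(t,x)\lesssim\bigl\|\,|v|_{n+2}(t,\cd)\bigr\|_2 .
\end{equation}

Fix $C_0\ge3+R_0+2\max c_I$. We call a function \emph{admissible} if it is smooth and vanishes both for $t\le1$ and for $|x|\ge C_0(1+t)$. Admissible forcing terms produce admissible solutions, with or without the obstacle.

Let $\Lambda(\rho)=(c^2\rho^2+m^2)^{1/2}$ and $\mu(\rho)=\Lambda'(\rho)^{-1/2}$. We use the same letters for the corresponding radial Fourier multipliers. Note that $\mu$ is constant if $m=0$, while $\mu\approx1+\rho^{-1/2}$ if $m>0$. For an interval $E\subset[0,T]$ put $F^\pm_E=\int_Ee^{\mp is\Lambda}F(s,\cd)\,ds$. We measure forcing terms by
$$
\|F\|_V=\max_\pm\,\sup\Bigl(\sum_E\|\mu F_E^\pm\|_2^2\Bigr)^{1/2},
$$
the supremum being over finite families of disjoint intervals. This is a quadratic variation norm of the type used by Koch and Tataru \cite{KT}.

\begin{proposition}\label{flat}
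If $v$ is admissible and $Pv=F$ in $[0,T]\times\R^3$, then
$$
X_n(v;T)\lesssim\ell(T)^{5/2}\sum_{|\alpha|\le n}\|Z^\alpha F\|_V .
$$
\end{proposition}

We first treat free waves. The basic tool is the trace inequality of Agmon and H\"ormander \cite{AH}: uniformly in $\rho>0$,
\begin{equation}\label{trace}
\int_{|\xi|=\rho}|\hat h|^2\,d\sigma\lesssim R\,\|h\|_2^2
\quad\text{if $h$ is supported in }|x|\le R.
\end{equation}
To see this, cover the sphere by six graphs of bounded slope, and use Plancherel's theorem in two variables and the Schwarz inequality in the third.

\begin{lemma}\label{free}
For $R>0$ and $x\in\R^3$,
\begin{align}
\|e^{\pm it\Lambda}h\|_{L^2(\R\times\{|x|<R\})}&\lesssim R^{1/2}\|\mu h\|_2,\label{kss}\\
|x|\,\|e^{\pm it\Lambda}h(x)\|_{L^2_t(\R)}&\lesssim\sum_{|\alpha|\le6}\|\mu\Omega^\alpha h\|_2.\label{flux}
\end{align}
\end{lemma}

\begin{proof}
Use polar coordinates in $\xi$, substitute $\tau=\Lambda(\rho)$, and apply Plancherel's theorem in $t$. Then \eqref{kss} follows from the dual of \eqref{trace}.

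Next, for $\omega\in S^2$ and $s>0$,
$$
\int_{S^2}e^{is\omega\cdot\vartheta}q(\vartheta)\,d\vartheta
=\frac{2\pi}{is}\bigl(e^{is}q(\omega)-e^{-is}q(-\omega)\bigr)
+O\bigl(s^{-1}\langle s\rangle^{-1}\|q\|_{C^4}\bigr).
$$
Indeed, the mean of $q$ over the circle $\omega\cdot\vartheta=p$ is a $C^2$ function of $p\in[-1,1]$, and one integrates by parts in $p$. Since $H^6(S^2)\subset C^4$, it follows that
\begin{equation}\label{rep}
r\,e^{\pm it\Lambda}h(r\omega)=\int_0^\infty e^{\pm it\Lambda(\rho)}
\bigl(e^{ir\rho}g_1(\rho,\omega)+e^{-ir\rho}g_2(\rho,\omega)+g_3(\rho,r\omega)\bigr)\,d\rho,
\end{equation}
where
$$
|g_1|+|g_2|+\langle r\rho\rangle|g_3|\lesssim
G(\rho):=\rho\,\|(1-\Delta_\omega)^3\hat h(\rho\cd)\|_{L^2(S^2)}.
$$
Plancherel's theorem in $t$ now gives \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Each component of $Dv(t,\cd)$ is a linear combination of terms $e^{\pm it\Lambda}\mathcal MF^\pm_{[0,t]}$, where $\mathcal M$ is $1$, $m\Lambda^{-1}$ or $\partial_k\Lambda^{-1}$, $1\le k\le3$. These operators are bounded on $L^2$, and their span is preserved by commutation with $\Omega$. Since $\mu\gtrsim1$, we get $\|Dv(t,\cd)\|_2\lesssim\|F\|_V$.

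For the space-time norms we use the Rademacher-Menshov decomposition. Bisect $[0,T]$ repeatedly until the intervals have length at most one, which takes $O(\ell(T))$ generations. Up to a null set, the triangle $\{0<s<t<T\}$ is the disjoint union of the squares $E\times E^+$, where $E$ and $E^+$ are the left and right halves of a bisected interval, and of the small triangles over the final intervals.

Within one generation the $E^+$ are disjoint, and so are the $E$. We apply Lemma \ref{free} to each $\mathcal MF_E^\pm$ and add the squares, summing \eqref{kss} over dyadic $R\lesssim T$. On a final interval $E$ the remaining term is $e^{\pm it\Lambda}\mathcal MF^\pm_{E\cap[0,t]}$. We estimate it at each fixed $t$, using \eqref{sob} for the pointwise norm, and note that
$$
\sum_E\sup_{t\in E}\|F^\pm_{E\cap[0,t]}\|_2^2\lesssim\|F\|_V^2 .
$$
Adding the generations, we obtain
$$
\|Dv\|_T\lesssim\ell(T)^{3/2}\|F\|_V,\qquad
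|x|\,\|Dv(\cd,x)\|_{L^2(0,T)}\lesssim\ell(T)\sum_{|\alpha|\le6}\|Z^\alpha F\|_V .
$$

It remains to include $\jx^{-1}v$. At fixed time this is Hardy's inequality. In the other two norms it costs a factor $\ell(T)$, as one sees by writing $v(r\omega)=-\int_r^{C_0(1+T)}\partial_rv\,dr$. We now apply these bounds to $Z^\alpha v$. The part of $[\,|v|_{n-6}]_T$ with $|x|\le1$ is controlled by $\|\,|v|_n\|_T$ through Sobolev embedding.
\end{proof}

The next lemma says that any product can be estimated with a logarithmic loss. The second term in \eqref{V1} accounts for the slowly moving Klein-Gordon waves.

\begin{lemma}\label{Vlemma}
If $F$ is supported in $|x|\le R$, with $R\ge2$, then
\begin{equation}\label{V1}
\|F\|_V\lesssim\log R\,\bigl(\|\jx^{1/2}F\|_{L^2_{t,x}}+\|\jx^{1/2}F\|_{L^2_xL^1_t}\bigr).
\end{equation}
If $F$ is supported in $|x|\le3$, then
\begin{equation}\label{V2}
\|F\|_V\lesssim\|F\|_{L^2_{t,x}}.
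\end{equation}
\end{lemma}

\begin{proof}
The squares of the norms on the right are superadditive over disjoint time intervals. It is therefore enough to bound $\|\mu F^\pm_E\|_2$ by these norms taken over $E$. Let $h_\tau=\int_Ee^{\mp is\tau}F(s,\cd)\,ds$. We use either \eqref{trace} on dyadic shells or the bound $|\hat h_\tau|\lesssim R\|\jx^{1/2}h_\tau\|_2$. This gives
$$
\|\mu F_E^\pm\|_2^2\lesssim\int_0^\infty\min(\log R,\,R^2\rho^2)\,
\|\jx^{1/2}h_{\Lambda(\rho)}\|_2^2\,\frac{d\rho}{\Lambda'(\rho)} .
$$
For $\rho\ge1$ we have $\Lambda'\approx1$, and Plancherel's theorem in $\tau$ applies. For $\rho\le1$ we use $|h_\tau|\le\int_E|F|\,ds$ and $1/\Lambda'\lesssim1/\rho$. The remaining integral is $O(\log^2R)$, which proves \eqref{V1}. If $R=3$, we note instead that $\min(1,\rho^2)/\Lambda'\lesssim\Lambda'$, and use Plancherel's theorem for all $\rho$.
\end{proof}

\section{Estimates near a light cone and at low frequencies}

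For $c_*>0$ and $1\le W\le c_*S/4$, consider the shell
$$
\Sigma=\{(t,x):\ S/2\le t\le2S,\ \bigl||x|-c_*t\bigr|\le W\}.
$$
Conservation of energy bounds the $L^2(\Sigma)$ norm of a free wave by $O(S^{1/2})$. One does better unless the wave is massless with speed $c_*$.

\begin{proposition}\label{cone}
If $(c,m)\ne(c_*,0)$, then
\begin{equation}\label{cone1}
\|e^{\pm it\Lambda}h\|_{L^2(\Sigma)}\lesssim
W^{1/2}\bigl\|(1+S^{1/4}|\nabla|)(1-\Delta_\omega)^3h\bigr\|_2 .
\end{equation}
If $(c,m)=(c_*,0)$, $Pv=0$, and $\bar\partial=\nabla_x+\frac{x}{c|x|}\partial_t$, then
\begin{equation}\label{cone2}
\|\bar\partial v\|_{L^2(\Sigma)}\lesssim W^{1/2}\|v'(0,\cd)\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
Put $r=c_*t+q$ in \eqref{rep}. For \eqref{cone1} it suffices to bound the $L^2(S/2,2S)$ norm in $t$ by $\|(1+S^{1/4}\rho)G\|_{L^2(d\rho)}$, uniformly in $|q|\le W$ and $\omega$. The term with $g_3$ is pointwise $O(S^{-1/2}\|G\|_{L^2})$, which is enough.

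The other two terms have phases $\pm t\Phi(\rho)$, where $\Phi=\Lambda+c_*\rho$ or $\Phi=\Lambda-c_*\rho$. On an interval where $\Phi'$ does not vanish, Plancherel's theorem bounds their contribution by $\|\,|\Phi'|^{-1/2}G\|_{L^2}$. If $m=0$, then $\Phi'$ is a nonzero constant. If $m>0$, then $\Lambda'(0)=0$, $\Lambda''>0$ and $c-\Lambda'\approx\langle\rho\rangle^{-2}$. Hence $|\Phi'|\gtrsim\langle\rho\rangle^{-2}$, except when $m>0$, $c>c_*$ and $\Phi=\Lambda-c_*\rho$.

In that case $\Phi'$ has a single, simple zero $\rho_0>0$. For $|\rho-\rho_0|\ge S^{-1/2}$ we have $|\Phi'|^{-1/2}\lesssim1+S^{1/4}\rho$. By the Schwarz inequality, the remaining interval contributes at most $CS^{1/2}S^{-1/4}$ times the $L^2$ norm of $G$ there. This proves \eqref{cone1}.

The energy flux of $v$ through the cone $|x|=ct+q$ is a positive multiple of the integral of $|\bar\partial v|^2$. Integrating in $q$ gives \eqref{cone2}.
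\end{proof}

Estimates like \eqref{cone2} were applied to null forms by Alinhac \cite{Al} and by Lindblad and Rodnianski \cite{LR}.

Given $0<\lambda\le1$, let $\Pi$ be the Fourier projection onto $|\xi|\le\lambda$ if $m>0$, and let $\Pi=0$ if $m=0$. Clearly
\begin{equation}\label{V3}
\|(1-\Pi)F\|_V\lesssim\lambda^{-1/2}\|F\|_{L^1_tL^2_x},
\qquad\text{and}\qquad
\|F\|_V\lesssim\|F\|_{L^1_tL^2_x}\ \text{ if }m=0 .
\end{equation}

\begin{corr}\label{dual}
If $(c,m)\ne(c_*,0)$, $\lambda\le S^{-1/2}$, and $F$ is smooth and supported in $\Sigma$, then
$$
\|(1-\Pi)F\|_V\lesssim\lambda^{-1/2}W^{1/2}\sum_{|\alpha|\le8}\|Z^\alpha F\|_{L^2_{t,x}} .
$$
\end{corr}

\begin{proof}
Apply the dual of \eqref{cone1} to $1_E(t)(1-\Delta)(1-\Delta_\omega)^3F$. On the frequency support of $1-\Pi$ we have $\mu(|\xi|)(1+S^{1/4}|\xi|)\langle\xi\rangle^{-2}\lesssim\lambda^{-1/2}$. Now square and sum over $E$.
\end{proof}

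We shall take $\lambda$ slightly larger than $1/S$. The remaining frequencies require some cancellation, and the next result is the only place where we look at resonances. A tilde denotes the space-time Fourier transform and a hat the spatial one. The trivial bound in \eqref{low} is $O(S)$.

\begin{proposition}\label{nonres}
Suppose that $m_I>0$ and $S\ge1$, and let $J,K$ be arbitrary. Let $a,b\in C_0^\infty(\R^{1+3})$ be supported in $S/4\le t\le4S$, with
\begin{gather*}
\sum_{|\alpha|\le2}\|\partial^\alpha a\|_{L^\infty_tL^2_x}+\|P_Ja\|_{L^2(\R^4)}
+\sup_{t,\zeta}|\hat a(t,\zeta)|\le1,\\
\|b\|_{L^\infty_tL^2_x}+\|P_Kb\|_{H^{-2}(\R^4)}\le1 .
\end{gather*}
Then
\begin{equation}\label{low}
\bigl|\widetilde{ab}\,(\pm\Lambda_I(|\xi|),\xi)\bigr|\lesssim S^{9/10},
\qquad|\xi|\le S^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
With $\tau_0=\pm\Lambda_I(|\xi|)$, we must estimate
$$
\int|\tilde a(\tau,\zeta)|\,|\tilde b(\tau_0-\tau,\xi-\zeta)|\,d\tau\,d\zeta .
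$$
The symbols of $c_J^{-2}P_J$ and $c_K^{-2}P_K$ at these two frequencies are
$$
q_J=|\zeta|^2+c_J^{-2}(m_J^2-\tau^2),\qquad
q_K=|\xi-\zeta|^2+c_K^{-2}\bigl(m_K^2-(\tau_0-\tau)^2\bigr).
$$
Thus $q_K-q_J=p(\tau)+O(|\xi|\langle(\tau,\zeta)\rangle)$, where
$$
p(\tau)=c_K^{-2}\bigl(m_K^2-(\tau\mp m_I)^2\bigr)-c_J^{-2}(m_J^2-\tau^2).
$$
The coefficient of $\tau$ is $\pm2m_Ic_K^{-2}\ne0$, so $p$ has degree one or two.

Let $\nu=S^{-2/5}$. Where $|p|\ge\nu$ or $|q_J|\ge\nu$, we have
$$
\nu\lesssim|q_J|+|q_K|+S^{-1/2}\langle(\tau,\zeta)\rangle .
$$
This region therefore contributes at most a constant times
$$
\nu^{-1}\bigl(\|P_Ja\|_{L^2}\|b\|_{L^2}+\|a\|_{H^2}\|P_Kb\|_{H^{-2}}
+S^{-1/2}\|a\|_{H^1}\|b\|_{L^2}\bigr)\lesssim\nu^{-1}S^{1/2}.
$$
In the rest of the domain, $\tau$ lies in at most two bounded intervals of length $O(\nu^{1/2})$. Since $|q_J|<\nu$, the same is true of $|\zeta|^2$. Hence $\zeta$ lies in a set of measure $O(\nu^{1/2})$. By Plancherel's theorem in $t$ and the bound on $\hat a$, the $L^2$ norm of $\tilde a$ over this region is $O(S^{1/2}\nu^{1/4})$. Its contribution is thus $O(S\nu^{1/4})$. Both bounds are $O(S^{9/10})$.
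\end{proof}

\section{Weighted and pointwise estimates outside star-shaped obstacles}

After a dilation, which changes the masses but not the hypotheses, we may assume that $\K\subset\{|x|<1\}$. Fix smooth radial cutoffs $\chi_0$ and $\chi$ such that $\chi_0=0$ for $|x|\le1$, $\chi_0=1$ for $|x|\ge2$, $\chi=0$ for $|x|\le2$, and $\chi=1$ for $|x|\ge3$. We study admissible solutions of
\begin{equation}\label{dir}
Pv=F\ \text{ in }\ext,\qquad v|_{\partial\K}=0,
\end{equation}
and we set
$$
\|F\|_Y=\|\chi F\|_V+\|F\|_{L^2([0,T]\times\{|x|<3\})} .
$$

\begin{theorem}\label{extX}
If $v$ is an admissible solution of \eqref{dir}, then
$$
X_n(v;T)\lesssim\ell(T)^5\sum_{|\alpha|\le n}\|Z^\alpha F\|_Y .
$$
\end{theorem}

\begin{theorem}\label{extpt}
Let $v$ be an admissible solution of \eqref{dir} for all $t\ge0$, and let $L\ge2$. Suppose that $F=0$ for $t\ge L$, and that $|Z^\alpha F|\le1$ for $|\alpha|\le n+10$. Then, for a constant $b_0>0$,
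\begin{equation}\label{pt}
|v|_n\lesssim L^{10}\Theta,\qquad
\Theta(t,x)=\begin{cases}\langle t\rangle^{-3/2},&m>0,\\
\jx^{-1}\exp\bigl(-b_0\bigl|t-|x|/c\bigr|/L\bigr),&m=0.\end{cases}
\end{equation}
Moreover, for $|\alpha|\le n$ the spatial Fourier transform of $\chi DZ^\alpha v$ is $O(L^{11})$, uniformly in $t$.
\end{theorem}

Both theorems follow from local energy decay by the cutoff argument of \cite{SS} and \cite{KSS3}. Let $U_m(t)h$ solve the homogeneous Dirichlet problem for $P$ with data $(0,h)$.

\begin{lemma}\label{led}
Let $\kappa(t)=\langle t\rangle^{-3/2}$ if $m>0$, and $\kappa(t)=e^{-b_0t}$ if $m=0$, with $b_0>0$ small enough. If $h$ is supported in $|x|\le3$, then
$$
\sum_{|\alpha|\le1}\|\partial^\alpha U_m(t)h\|_{L^2(|x|<4)}\lesssim\kappa(t)\|h\|_2 .
$$
\end{lemma}

\begin{proof}
For $m=0$ this is the exponential decay theorem of Lax, Morawetz and Phillips \cite{LMP}, combined with Poincar\'e's inequality. If $\K=\emptyset$ it is Huygens' principle.

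For $m>0$ the rate is also known; compare \cite{BB}. We deduce it from the classical Bessel function identity
$$
\frac{\sin t\sqrt{\tau^2+m^2}}{\sqrt{\tau^2+m^2}}=\int_0^tJ_0(z)\cos s\tau\,ds,
\qquad z=m\sqrt{t^2-s^2}.
$$
Integration by parts and the spectral theorem give
$$
U_m(t)=U_0(t)-\int_0^tk(t,s)U_0(s)\,ds,\qquad k=m^2s\,J_1(z)/z .
$$
Here $\partial_tk=-m^4st\,J_2(z)/z^2$. Thus $|k|+|\partial_tk|$ is $O(s\langle t\rangle^{-3/2})$ for $s\le t/2$, and is $O(\langle t\rangle^2)$ for all $s\le t$. The claim follows from the case $m=0$.
\end{proof}

We also recall that, by elliptic regularity, a function $v$ vanishing on $\partial\K$ satisfies at each time
\begin{equation}\label{ell}
\sum_{|\alpha|\le n+1}\|\partial^\alpha v\|_{L^2(|x|<3)}\lesssim
\sum_{k\le n}\bigl\|\,|\partial_t^kv|_0\bigr\|_{L^2(|x|<4)}
+\sum_{|\alpha|\le n-1}\|\partial^\alpha Pv\|_{L^2(|x|<4)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{extX}]
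Let $v_0$ be the admissible solution of $Pv_0=\chi F$ in Minkowski space, and write $v=\chi_0v_0+v_1$. Then $v_1$ vanishes on $\partial\K$, and
\begin{gather*}
Pv_1=H:=(1-\chi)F+c^2[\Delta,\chi_0]v_0,\\
P(\chi_0v_1)=H_1:=\chi_0H-c^2[\Delta,\chi_0]v_1 .
\end{gather*}
The second equation holds in all of $\R^3$. Both $H$ and $H_1$ are supported in $|x|\le3$. Let $e_n(t)=\sum_{|\alpha|\le n}\|\partial^\alpha H(t,\cd)\|_2$. We apply Duhamel's principle and Lemma \ref{led} to $\partial_t^kv_1$ for $k\le n$, and then use \eqref{ell}. The last term of \eqref{ell} is $O(\int_{t-1}^te_n)$, so
\begin{equation}\label{conv}
\sum_{|\alpha|\le n+1}\|\partial^\alpha v_1(t,\cd)\|_{L^2(|x|<3)}
\lesssim\int_0^t\kappa(t-s)\,e_n(s)\,ds .
\end{equation}
Since $\kappa\in L^1\cap L^2$, it follows that
$$
X_n\bigl((1-\chi_0)v_1;T\bigr)+\sum_{|\alpha|\le n}\|Z^\alpha H_1\|_{L^2_{t,x}}
\lesssim\|e_n\|_{L^2(0,T)}\lesssim X_n(v_0;T)+\sum_{|\alpha|\le n}\|Z^\alpha F\|_Y .
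$$
We finish by applying Proposition \ref{flat} to $v_0$ and to $\chi_0v_1$. The terms $[Z^\alpha,\chi]F$ and $Z^\alpha H_1$ are handled by \eqref{V2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extpt}]
Suppose first that $Pw=G$ in Minkowski space with zero data, where $G$ is supported in $|x|\lesssim L$ and $|\partial_x^\beta G|\le\kappa(t/L)$ for $|\beta|\le3$. Then
\begin{equation}\label{flatpt}
|w|\lesssim L^5\Theta .
\end{equation}
For $m=0$ this is immediate from the retarded potential formula. For $m>0$ it follows from Duhamel's principle and the standard dispersive estimate (see \cite[Chapter 7]{H})
$$
\|\Lambda^{-1}\sin(t\Lambda)h\|_\infty\lesssim\langle t\rangle^{-3/2}\sum_{|\beta|\le3}\|\partial_x^\beta h\|_{L^1}.
$$

Now decompose $v$ as above. By \eqref{flatpt}, $|Z^\alpha v_0|\lesssim L^5\Theta$ for $|\alpha|\le n+7$. Hence $e_{n+6}(t)\lesssim L^5\kappa(t/L)$. We have $\int_0^t\kappa(t-s)\kappa(s/L)\,ds\lesssim\kappa(t/L)$, so \eqref{conv} and Sobolev embedding give
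$$
|\partial^\alpha v_1|\lesssim L^5\kappa(t/L),\qquad |x|<3,\quad|\alpha|\le n+5 .
$$
The same bound holds for $Z^\alpha H_1$ when $|\alpha|\le n+4$. A second application of \eqref{flatpt} gives $|Z^\alpha(\chi_0v_1)|\lesssim L^{10}\Theta$ for $|\alpha|\le n+1$. This proves \eqref{pt}.

Finally, $P(\chi Z^\alpha v)=\chi Z^\alpha F-c^2[\Delta,\chi]Z^\alpha v$ has $L^1_{t,x}$ norm $O(L^{11})$, by \eqref{pt}. By Duhamel's formula this norm bounds the Fourier transform of $D(\chi Z^\alpha v)$. The term $(\nabla\chi)Z^\alpha v$ is $O(L^{10})$ in $L^1_x$.
\end{proof}

\section{Energy estimates for perturbed operators outside star-shaped obstacles}

We return to systems. Let $\gamma^{kl}(t,x)=\gamma^{lk}(t,x)$ be smooth real symmetric $d\times d$ matrices, and let $P_\gamma=P-\sum\gamma^{kl}\partial_k\partial_l$. We use the multiplier method of Morawetz \cite{Mo}, in the form developed for wave equations by Rodnianski (appendix to \cite{St}) and by Metcalfe and Sogge \cite{MS2}.

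\begin{proposition}\label{mor}
Suppose that $\sup|\gamma|$ is sufficiently small. Let $w$ be smooth and vanish on $\partial\K$ and for $|x|\ge C_0(1+t)$. Set
$$
\mathcal R(w)=\|Dw(0,\cd)\|_2^2+\int_0^T\!\!\int_\ext
\Bigl(\sum_I|(P_\gamma w)^I|\,|w^I|_0+(|\gamma|+|\gamma'|)\,|w|_0^2\Bigr)\,dx\,dt .
$$
Then
\begin{gather}
\sup_{t\le T}\bigl\|\,|w|_0(t,\cd)\bigr\|_2^2
+\bigl\|\,|w|_0\bigr\|^2_{L^2([0,T]\times\{|x|<4\})}\lesssim\mathcal R(w),\label{mor1}\\
\|w'\|_T^2\lesssim\ell(T)\bigl(\mathcal R(w)+\|w\|_T^2\bigr).\label{mor2}
\end{gather}
\end{proposition}

\begin{proof}
We sum over repeated lower case indices. The symmetry of $\gamma$ gives, for $0\le i\le3$,
\begin{equation}\label{div}
\langle\gamma^{kl}\partial_k\partial_lw,\partial_iw\rangle
=\partial_k\langle\gamma^{kl}\partial_lw,\partial_iw\rangle
-\tfrac12\partial_i\langle\gamma^{kl}\partial_kw,\partial_lw\rangle+O(|\gamma'||w'|^2).
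\end{equation}
Pair $P_\gamma w$ with $\partial_tw$, which vanishes on $\partial\K$, and integrate. The energy density is comparable to $|Dw|^2$. With Hardy's inequality, this bounds the first term in \eqref{mor1}.

For $R\ge1$ let
$$
\mathbf h=x\,(R^2+|x|^2)^{-1/2},\qquad\beta_R=R^2(R^2+|x|^2)^{-3/2},
$$
so that the matrix $(\partial_k\mathbf h_l)$ is at least $\beta_R$ times the identity. Let $\sigma=\frac12(\operatorname{div}\mathbf h-\beta)$, where $0<\beta\le\beta_R$ will be chosen below. We pair $P_\gamma w$ with $\mathbf h\cdot\nabla w+\sigma w$ and integrate by parts, using \eqref{div}. The terms at $t=0$ and $t=T$ are $O(\mathcal R(w))$, by what was just proved. So are the interior terms containing $\gamma$ or $\gamma'$. There remain the integral over $[0,T]\times\partial\K$ of
$$
\tfrac12(\mathbf h\cdot\vec n)\Bigl(\sum_Ic_I^2(\partial_{\vec n}w^I)^2
+\sum_{k,l=1}^3n_kn_l\langle\gamma^{kl}\partial_{\vec n}w,\partial_{\vec n}w\rangle\Bigr),
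$$
where $\vec n$ is the normal pointing out of $\K$, and the interior integral of
\begin{multline*}
\sum_I\Bigl(\frac\beta2\bigl((\partial_tw^I)^2-c_I^2|\nabla w^I|^2-m_I^2(w^I)^2\bigr)
+c_I^2\,\partial_k\mathbf h_l\,\partial_kw^I\partial_lw^I-\frac{c_I^2}2\Delta\sigma\,(w^I)^2\Bigr)\\
\ge\frac12\sum_I\Bigl(\beta(\partial_tw^I)^2+\beta c_I^2|\nabla w^I|^2
-(m_I^2\beta+c_I^2\Delta\sigma)(w^I)^2\Bigr).
\end{multline*}
The boundary term is nonnegative, because $\K$ is star-shaped and $\gamma$ is small. Hence the integral of the last line is at most $C\mathcal R(w)$.

First take $R=1$, so that $\Delta\operatorname{div}\mathbf h=-15\jx^{-7}$. If $\beta$ is a small multiple of $\jx^{-7}$, the last line dominates $\jx^{-7}(|w'|^2+|w|^2)$. This completes the proof of \eqref{mor1}.

Next take $\beta=\beta_R$. Then $\beta\gtrsim1/R$ for $|x|<R$, and $\beta+|\Delta\sigma|\lesssim\jx^{-1}$. Consequently
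$$
R^{-1}\|w'\|^2_{L^2([0,T]\times\{|x|<R\})}\lesssim\mathcal R(w)+\|w\|_T^2 .
$$
Summing over dyadic $R\lesssim T$ gives \eqref{mor2}.
\end{proof}

\section{Estimates for products involving the early part of the solution}

We use the standard local theory for \eqref{eq} in the following form. For each fixed $T_0$ and small $\e$, there is a unique smooth solution on $[0,T_0]$, and $\sum_{|\alpha|\le102}\|\partial^\alpha u(t,\cd)\|_2\le C_{T_0}\e$. It continues as a smooth solution, vanishing for $|x|\ge C_0(1+t)$, as long as $\sum_{|\alpha|\le70}\|\partial^\alpha Du(t,\cd)\|_2$ stays small. See \cite[\S9]{KSS1}, and \cite[\S10]{KSS3} for the extension to systems satisfying \eqref{symm}. The mass terms are of lower order and do not affect this theory.

Fix $\psi\in C^\infty(\R)$ with $\psi=1$ for $t\le1$ and $\psi=0$ for $t\ge2$. Put $\phi_0=\psi$, and $\phi_j(t)=\psi(2^{-j}t)-\psi(2^{1-j}t)$ for $j\ge1$. Let $u_j$ be the admissible solution of the linear Dirichlet problem $Pu_j=F_j$, where
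$$
F_0=-2\psi'\partial_tu-\psi''u,\qquad F_j=\phi_j\,Q(u,u),\quad j\ge1 .
$$
Then $(1-\psi)u=\sum_{j\ge0}u_j$, and the sum is locally finite. Let
$$
\delta=10^{-4},\qquad\theta=\delta/12,\qquad\delta_{70}=0,\qquad\delta_{100}=\delta .
$$
Let $\eta=A\e$, where $A\ge1$ will be chosen later, and suppose that $A^3\e$ is small. In particular $\eta^2\le\e$ and $\eta^3\le\e^2$. We assume that $u$ exists on $[0,T_*]$ and that, for all $2\le T\le T_*$,
\begin{gather}
\sup_{t\le T}\bigl\|\,|u|^*_n(t,\cd)\bigr\|_2+\ell(T)^{-12}\bigl\|\,|u|_n^*\bigr\|_T
\le\eta\,T^{\delta_n},\qquad n=70,\,100,\label{H1}\\
X_{60}(u_j;T)\le\eta\,\ell(T)^5(1+j)^{-40},\qquad j\ge0 .\label{H2}
\end{gather}
We shall show that these bounds then hold with $\eta$ replaced by $C\e$. From here on, no constant depends on $A$, $\e$, $j$ or $T$.

Let $j_0$ be a large integer, depending only on the speeds. By the local theory and \eqref{V1},
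\begin{equation}\label{smallj}
\sum_{|\alpha|\le100}\|Z^\alpha F_j\|_Y\lesssim\e,\qquad j\le j_0 .
\end{equation}
Here and below, the $I$-th component of a forcing term is measured in the norm $Y=Y_I$ associated with $P_I$.

For the rest of this section fix $j>j_0$, put $S=2^j$, and suppose that $T>S/2$. On the time interval $E_j=[S/2,\min(2S,T)]$ we write $u=y+z$, where
$$
y=y_j=\sum_{i\le\theta j}u_i,\qquad z=z_j=\sum_{i>\theta j}u_i .
$$
Let $\|\cd\|_{E_j}$ and $[\cd]_{E_j}$ be the norms $\|\cd\|_T$ and $[\cd]_T$ restricted to $t\in E_j$, and set
$$
\{a\}=[a]_{E_j}+\sup_{t\in E_j,\,x}\jx|a| .
$$
If $F$ is supported where $t\in E_j$ and $|x|\lesssim S$, then \eqref{V1} and the Schwarz inequality in $t$ show that
\begin{equation}\label{prod}
|F|\le|a|\,|b|\quad\Longrightarrow\quad\|F\|_Y\lesssim j\,\{a\}\,\|b\|_{E_j}.
\end{equation}
By \eqref{sob}, \eqref{H1} and \eqref{H2},
\begin{equation}\label{new}
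\{|z|_{51}\}\lesssim\eta j^{-34},\qquad\{|u|_{51}\}\lesssim\eta j^5,\qquad
\jx\,|u|_{51}\lesssim\eta .
\end{equation}

The forcing term of $y$ vanishes for $t\ge L=2S^\theta$, and $L<S/4$. Thus $y$ extends to all times. By \eqref{sob} and \eqref{H1}, $|Z^\alpha Py|\lesssim\eta L$ for $|\alpha|\le95$. Since $L^{12}\lesssim S^\delta$, Theorem \ref{extpt} gives, for $S/4\le t\le4S$,
\begin{equation}\label{old}
|y^J|_{85}\lesssim\begin{cases}
\eta S^{-3/2+\delta},&\text{if }m_J>0,\\
\eta S^{-1+\delta},&\text{if }m_J=0,\\
\eta S^{-10},&\text{if $m_J=0$ and }\bigl||x|-c_Jt\bigr|\ge S^\delta/2 .
\end{cases}
\end{equation}
It also shows that the Fourier transform of $\chi DZ^\alpha y$ is $O(\eta S^\delta)$ for $|\alpha|\le85$. Furthermore,
\begin{equation}\label{both}
\bigl\|\,|v|_{85}(t,\cd)\bigr\|_2+\sup_x\,\jx\,|v|_{83}(t,x)\lesssim\eta S^\delta .
\end{equation}
This holds for $v=y$ and $S/4\le t\le4S$ by \eqref{pt}, and for $v=u$ and $t\in E_j$ by \eqref{H1}. When $m_J=0$ we set
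$$
\Sigma_J=\{(t,x):\ t\in E_j,\ \bigl||x|-c_Jt\bigr|\le S^\delta\}.
$$

\begin{lemma}\label{shell}
Let $m_J=0$, and let $v$ be $u$ or $y$. Then
\begin{alignat}{2}
\bigl\|\,|v^K|_{72}\bigr\|_{L^2(\Sigma_J)}&\lesssim\eta S^{1/4+2\delta},&\qquad&K\not\sim J,\label{sh1}\\
\sum_{|\alpha|\le72}\|\bar\partial Z^\alpha v^K\|_{L^2(\Sigma_J)}&\lesssim\eta S^{2\delta},&&K\sim J,\label{sh2}
\end{alignat}
where $\bar\partial$ is defined using the speed $c_J$.
\end{lemma}

\begin{proof}
For $|\alpha|\le72$, let $w=\chi(20x/(c_JS))Z^\alpha v^K$. This function is defined on all of $\R^3$ and agrees with $Z^\alpha v^K$ near $\Sigma_J$. On its support $|x|\approx S$. By the last bound in \eqref{new}, $|Z^\beta P_Kw|\lesssim S^{-1}|v|_{80}$ for $|\beta|\le7$. So \eqref{both} gives
$$
\sum_{|\beta|\le7}\bigl(\|Z^\beta Dw(S/2,\cd)\|_2+\|Z^\beta P_Kw\|_{L^1(E_j;L^2)}\bigr)
\lesssim\eta S^\delta .
$$
Duhamel's principle and Proposition \ref{cone}, with $W=S^\delta$, now give the required bounds for $Dw$ and for $\bar\partial w$. Finally, $\|w(t,r\cd)\|_{L^2(S^2)}\le r^{-1/2}\|\nabla w(t,\cd)\|_2$, so that $\|\jx^{-1}w\|_{L^2(\Sigma_J)}\lesssim\eta S^{2\delta}$.
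\end{proof}

By a \emph{factor of $v^K$ of order $n$} we mean a component of $DZ^\alpha v^K$ or of $(Z^\alpha v^K)''$, with $|\alpha|\le n$. We let $\varphi$ denote $\phi_j$ or one of its first $100$ derivatives.

\begin{lemma}\label{gain}
Let $a$ be a factor of $y^J$, and let $b$ be a factor of $u^K$ or $y^K$, both of order $71$. If $I\not\sim J$, then
$$
\|\varphi ab\|_{Y_I}\lesssim\eta^2S^{-1/100}.
$$
If $m_J>0$, this also holds when $b$ is a factor of $u^K$ of order $100$.
\end{lemma}

\begin{proof}
In all cases $\|b(t,\cd)\|_2\lesssim\eta S^\delta$ on $E_j$. By \eqref{old}, the local part of the $Y_I$ norm is $O(\eta^2S^{-1+2\delta})$. It remains to bound $\|F\|_V$ for $F=\chi\varphi ab$. We define $\Pi$ using $\lambda=S^{-29/30}$.

We first estimate $(1-\Pi)F$. If $m_J>0$, then $\|F\|_{L^1_tL^2_x}\lesssim\eta^2S^{-1/2+2\delta}$, and we use \eqref{V3}. If $m_J=0$, we split $F$ by means of the cutoff $\psi(2S^{-\delta}||x|-c_Jt|)$. The piece away from the cone is negligible, by \eqref{old} and \eqref{V3}. The other piece is supported in $\Sigma_J$, and its $Z$ derivatives of order at most $8$ are $O(\eta^2S^{-1/2+2\delta})$ in $L^2_{t,x}$. Since $I\not\sim J$, Corollary \ref{dual} applies to it. In either case
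$$
\|(1-\Pi)F\|_V\lesssim\eta^2\lambda^{-1/2}S^{-1/2+3\delta}=\eta^2S^{-1/60+3\delta}.
$$

We turn to $\Pi F$, and so we may assume that $m_I>0$. We claim that for every interval $E\subset E_j$,
\begin{equation}\label{claim}
M_E:=\sup_{|\xi|\le\lambda}|\widehat{F^\pm_E}(\xi)|\lesssim\eta^2S^{9/10+3\delta}.
\end{equation}
Choose $\varphi_E\in C_0^\infty(E)$ which equals $\varphi$ at the points of $E$ whose distance from the endpoints exceeds one. We can arrange that $\varphi_E$ is bounded in $C^2$, and that $\varphi_E'$ and $\varphi_E''$ are bounded in $L^2$. Since $\|F(t,\cd)\|_{L^1}\lesssim\eta^2S^{2\delta}$, replacing $1_E\varphi$ by $\varphi_E$ changes $M_E$ by $O(\eta^2S^{2\delta})$. Now $\chi\varphi_Eab=a_1b_1$, where
$$
a_1=\bigl(\psi(t/(2S))-\psi(4t/S)\bigr)\chi a,\qquad b_1=\varphi_E\chi_0b .
$$

We have $P_Ja=0$ for $t\ge S/4$. Hence \eqref{old}, \eqref{both} and the bound on the Fourier transform show that $a_1$ satisfies the hypothesis of Proposition \ref{nonres}, up to a factor $C\eta S^\delta$.

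For $b_1$, note that $P_Kb$ is either zero or a multiple of $\partial^\beta Z^\alpha Q^K(u,u)$, with $|\beta|\le2$ and $|\alpha|\le100$. Writing $[P_K,\varphi_E\chi_0]b$ in divergence form, we find that
$$
\|P_Kb_1\|_{H^{-2}}\lesssim\sum_{|\alpha|\le100}\|Z^\alpha Q(u,u)\|_{L^2(E_j;L^2)}
+\|b\|_{L^\infty(E_j;L^2)}+\|b\|_{L^2(E_j\times\{|x|<2\})}.
$$
By \eqref{new}, $|Z^\alpha Q(u,u)|\lesssim\jx^{-1}|u|^*_{100}$. So the right side is $O(\eta S^{2\delta})$, by \eqref{H1} and \eqref{old}. Proposition \ref{nonres} now gives \eqref{claim}.

For disjoint intervals we also have $\sum_EM_E\le\|F\|_{L^1_{t,x}}\lesssim\eta^2S^{1+2\delta}$. Since $\int_{|\xi|\le\lambda}\mu^2\,d\xi\lesssim\lambda^2$, we conclude that
$$
\|\Pi F\|_V\lesssim\lambda\,\sup\Bigl(\sum_EM_E^2\Bigr)^{1/2}
\lesssim\eta^2\lambda S^{19/20+3\delta}=\eta^2S^{-1/60+3\delta}.
$$
As $3\delta<\frac1{60}-\frac1{100}$, the proof is complete.
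\end{proof}

Let $\mathcal N$ be the space of bilinear forms \eqref{Q} which satisfy \eqref{null}. It is finite dimensional and invariant under spatial rotations. Differentiating the action of the rotations shows that, for $\tilde Q\in\mathcal N$,
\begin{equation}\label{leib}
Z\tilde Q(v,w)=\tilde Q(Zv,w)+\tilde Q(v,Zw)+\tilde Q_Z(v,w),\qquad\tilde Q_Z\in\mathcal N,
\end{equation}
with $\tilde Q_Z=0$ if $Z$ is a translation. We can now prove the main result of this section.

\begin{proposition}\label{block}
Let $\tilde Q\in\mathcal N$, let $|\alpha|,|\beta|\le71$, and let $v$ be $u$ or $y$. If $G=\tilde Q(Z^\alpha y,Z^\beta v)$ or $G=\tilde Q(Z^\beta v,Z^\alpha y)$, then
\begin{gather}
\|\varphi G\|_Y\lesssim\eta^2S^{-1/100},\label{b1}\\
\sum_I\int_{E_j}\int_\ext|G^I|\,|u^I|_{71}\,dx\,dt\lesssim\eta^3S^{-1/100}.\label{b2}
\end{gather}
\end{proposition}

\begin{proof}
Let $G^I_{JK}$ be the part of $G^I$ which involves $y^J$ and $v^K$. All norms below are taken over $t\in E_j$.

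\smallskip\noindent{\bf Case 1:} $m_J>0$. Lemma \ref{gain} gives \eqref{b1}. Also $\|G^I_{JK}\|_{L^1_tL^2_x}\lesssim\eta^2S^{-1/2+2\delta}$, and together with \eqref{both} this gives \eqref{b2}.

\smallskip\noindent{\bf Case 2:} $m_J=0$ and $I\not\sim J$. Again \eqref{b1} follows from Lemma \ref{gain}. In \eqref{b2} the complement of $\Sigma_J$ is negligible, by \eqref{old}. By \eqref{sh1}, the contribution of $\Sigma_J$ is at most
$$
\|G^I_{JK}\|_{L^2_{t,x}}\bigl\|\,|u^I|_{71}\bigr\|_{L^2(\Sigma_J)}
\lesssim\eta^2S^{-1/2+2\delta}\cdot\eta S^{1/4+2\delta}.
$$

\smallskip\noindent{\bf Case 3:} $I\sim J$. We claim that
\begin{equation}\label{case3}
\|G^I_{JK}\|_{L^2_{t,x}}\lesssim\eta^2S^{-3/4+3\delta}.
\end{equation}
As before, only $\Sigma_J$ matters. If $K\not\sim J$, then \eqref{case3} follows from \eqref{old} and \eqref{sh1}. If $K\sim J$, write $\partial_k=\xi_k\partial_t+\bar\partial_k$, where $\xi=(1,-x/(c_J|x|))$ and $\bar\partial_0=0$. Then
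$$
\partial_k\partial_l=\xi_k\xi_l\partial_t^2+\xi_k\bar\partial_l\partial_t+\bar\partial_k\partial_l .
$$
By \eqref{null}, the terms which contain no $\bar\partial$ cancel. Thus
$$
|G^I_{JK}|\lesssim\sum_{|\nu|\le72}\bigl(|\bar\partial Z^\nu y^J|\,|v^K|_{72}
+|y^J|_{72}\,|\bar\partial Z^\nu v^K|\bigr),
$$
and \eqref{case3} follows from \eqref{sh2} and \eqref{both}.

By \eqref{case3}, $\|G^I_{JK}\|_{L^1_tL^2_x}\lesssim\eta^2S^{-1/4+3\delta}$. Since $m_I=0$, we obtain \eqref{b1} from \eqref{V3}, and we obtain \eqref{b2} from \eqref{both}.
\end{proof}

\section{Global existence for multiple speed systems}

We now improve \eqref{H1} and \eqref{H2}. We begin with the estimates that come from Theorem \ref{extX}. Because of \eqref{smallj}, we need only consider $F_j$ for $j>j_0$.

\medskip\noindent{\bf Estimates of order 70.}
Let $|\alpha|\le70$. By \eqref{leib}, $Z^\alpha F_j$ is a sum of terms
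\begin{equation}\label{terms}
\varphi\,\tilde Q(Z^{\alpha_1}u,Z^{\alpha_2}u),\qquad
\tilde Q\in\mathcal N,\quad|\alpha_1|+|\alpha_2|\le|\alpha| .
\end{equation}
In the argument which carries fewer vector fields we write $u=y+z$. The term with $y$ is covered by \eqref{b1}. The term with $z$ is $O(|z|_{51}|u|^*_{70})$. By \eqref{prod}, \eqref{new} and \eqref{H1}, its $Y$ norm is $O(j\cdot\eta j^{-34}\cdot\eta j^{12})$. Theorem \ref{extX} therefore gives
$$
X_{70}(u_j;T)\lesssim\e\,\ell(T)^5(1+j)^{-21},\qquad j\ge0,\quad2\le T\le T_* .
$$
Summing, we obtain
\begin{equation}\label{mid}
\bigl\|\,|u|_{70}\bigr\|_T\lesssim\e\,\ell(T)^5,\qquad
\bigl\|\,|z_j|_{70}\bigr\|_{E_j}\lesssim\e j^{-15}.
\end{equation}

\medskip\noindent{\bf Estimates of order 60.}
If $|\alpha|\le60$, we split both arguments in \eqref{terms}. Apart from terms covered by \eqref{b1}, we are left with $\varphi\tilde Q(Z^{\alpha_1}z,Z^{\alpha_2}z)$, which is $O(|z|_{51}|z|_{70})$. By \eqref{prod}, \eqref{new} and \eqref{mid}, its $Y$ norm is $O(\eta\e j^{-48})$. Hence
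\begin{equation}\label{I2}
X_{60}(u_j;T)\lesssim\e\,\ell(T)^5(1+j)^{-40}.
\end{equation}
This is the required improvement of \eqref{H2}.

\medskip\noindent{\bf Estimates of order 100.}
If $|\alpha|\le100$, each component of $Z^\alpha F_j$ is a linear combination of terms $\varphi ab$. Here $a$ is a factor of some $u^J$ of order $50$, and $b$ is a factor of some $u^K$ of order $100$.

If $m_J>0$, we split $a$ according to $u=y+z$. Lemma \ref{gain} handles the first part. By \eqref{prod}, the second contributes $O(\eta^2j^{-21}S^\delta)$.

If $m_J=0$, then $\{a1_{\Sigma_J^c}\}\lesssim\eta j^{-34}$, by \eqref{new} and \eqref{old}. So the complement of $\Sigma_J$ also contributes $O(\eta^2j^{-21}S^\delta)$. On $\Sigma_J$ we have $|x|\approx S$, and so the fixed time bound in \eqref{H1} gives $\|b1_{\Sigma_J}\|_{E_j}\lesssim\eta S^\delta$. Since $\{a\}\lesssim\eta j^5$, this part contributes $O(\eta^2j^6S^\delta)$.

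We sum over those $j$ with $2^{j-1}<T$, and use Theorem \ref{extX} and \eqref{mid}. The result is
\begin{equation}\label{first}
\bigl\|\,|u|_n\bigr\|_T\lesssim\e\,\ell(T)^{11}T^{\delta_n},\qquad n=70,\,100 .
\end{equation}

\medskip\noindent{\bf Energy estimates.}
It remains to recover one derivative, and to remove the logarithms from the fixed time bounds. For $j\le j_0$ we set $y_j=0$ and $z_j=u$. We shall apply Proposition \ref{mor} with
$$
\gamma=\gamma(Du)\ \text{ if }n=100,\qquad
\gamma=\sum_{j\ge0}\phi_j\,\gamma(Dz_j)\ \text{ if }n=70 .
$$
In both cases $\gamma$ is symmetric and $O(\eta)$. Let $w=\partial^\beta Z^\alpha u$, with $|\beta|\le1$ and $|\alpha|\le n$, so that $|w^I|_0\lesssim|u^I|_n^*$. The quantity $\mathcal R(w)$ makes sense even if $w$ does not vanish on $\partial\K$, and we claim that
\begin{equation}\label{Rw}
\mathcal R(w)\lesssim\e^2T^{2\delta_n}.
\end{equation}
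The data and the times $t\le2^{j_0+1}$ contribute $O(\e^2)$, by the local theory. By \eqref{leib}, $Pw$ is the sum of $Q(u,w)$ and of terms
$$
\tilde Q(\partial^{\beta_1}Z^{\alpha_1}u,\partial^{\beta_2}Z^{\alpha_2}u),\qquad
|\alpha_1|+|\alpha_2|\le n,\quad|\beta_1|+|\beta_2|\le1,\quad|\alpha_2|+|\beta_2|\le n .
$$
In each of these latter terms, the factors coming from either argument are $O(|u|^*_n)$. Those coming from the argument with fewer vector fields are $O(|u|_{51})$.

Suppose that $n=100$. Then the integrand in $\mathcal R(w)$ is $O(|u|_{51}(|u|^*_{100})^2)$. For $t\in E_j$,
\begin{equation}\label{dec}
|u|_{51}\lesssim\eta S^{-1}+\eta j^{-34}\jx^{-1}.
\end{equation}
Indeed, on the shells $\Sigma_J$ this is the last bound in \eqref{new}. Off them it follows from \eqref{old} and the first bound in \eqref{new}. By \eqref{H1}, the interval $E_j$ therefore contributes $O(\eta^3S^{2\delta}(1+j^{-10}))$. Summing over $j$ gives \eqref{Rw}.

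Suppose that $n=70$. We multiply each term of $Pw$ by $\sum\phi_j=1$, and write $u=y_j+z_j$ in the argument with fewer vector fields. In $Q(u,w)$ we do this in the first argument. The quasilinear part of $\sum\phi_jQ(z_j,w)$ is exactly what has been included in $P_\gamma$. The other terms containing $z_j$ are $O(|z_j|_{51}|u|^*_{70})$. Together with the terms of $\mathcal R(w)$ containing $\gamma$ and $\gamma'$, they contribute at most
$$
C\sum_{j>j_0}\{|z_j|_{51}\}\,\bigl\|\,|u|^*_{70}\bigr\|_{E_j}^2
\lesssim\eta^3\sum_j j^{-34+24}\lesssim\e^2 .
$$
By \eqref{b2}, the terms containing $y_j$ contribute $O(\eta^3\sum2^{-j/100})$. This proves \eqref{Rw}.

We first use \eqref{Rw} for $w=\partial_t^ku$, $k\le n+1$. These functions vanish on $\partial\K$, so \eqref{mor1} applies. By \eqref{dec} and \eqref{H1}, the function
$$
t\mapsto\sum_{|\alpha|\le n}\|\partial^\alpha Q(u,u)(t,\cd)\|_{L^2(|x|<4)}
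$$
is $O(\eta^2T^{\delta_n})$ in both $L^2(0,T)$ and $L^\infty(0,T)$. Hence \eqref{ell} gives
\begin{equation}\label{loc}
\sum_{|\alpha|\le n+2}\Bigl(\sup_{t\le T}\|\partial^\alpha u(t,\cd)\|_{L^2(|x|<3)}
+\|\partial^\alpha u\|_{L^2([0,T]\times\{|x|<3\})}\Bigr)\lesssim\e T^{\delta_n}.
\end{equation}

For general $w=\partial^\beta Z^\alpha u$ we apply Proposition \ref{mor} to $\chi w$. The commutator $[P_\gamma,\chi]w$ is supported in $|x|\le3$ and involves at most $n+2$ derivatives of $u$. So \eqref{Rw} and \eqref{loc} give $\mathcal R(\chi w)\lesssim\e^2T^{2\delta_n}$. Now \eqref{mor1} bounds $|u|_n^*$ at fixed times in the region $|x|\ge3$. When $|\beta|=1$ we have $\|\chi w\|_T\lesssim\|\,|u|_n\|_T$. Thus \eqref{mor2} and \eqref{first} bound the weighted norm of $(Z^\alpha u)''$ in that region. Together with \eqref{first} and \eqref{loc}, this shows that
\begin{equation}\label{I1}
\sup_{t\le T}\bigl\|\,|u|^*_n(t,\cd)\bigr\|_2+\ell(T)^{-12}\bigl\|\,|u|_n^*\bigr\|_T
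\lesssim\e T^{\delta_n},\qquad n=70,\,100 .
\end{equation}

\medskip\noindent{\bf End of proof of Theorems \ref{main} and \ref{mink}.}
Choose $A$ larger than twice the constants in \eqref{I2} and \eqref{I1}. By the local theory, \eqref{smallj} and Theorem \ref{extX}, we may also take $A$ so large that \eqref{H1} and \eqref{H2} hold for $T_*=2$. Then choose $\e_0$ so that $A^3\e_0$ is small. The left sides of \eqref{H1} and \eqref{H2} are continuous in $T$, and only finitely many $u_j$ are nonzero on a bounded time interval. The continuity argument and the local theory now show that $u$ is global, and that \eqref{H1} and \eqref{H2} hold for all $T$. This bounds the first term in \eqref{concl}.

For $t\ge2^{j+1}$, $u_j$ coincides with a solution $u_{j,+}$ of the homogeneous Dirichlet problem. By conservation of energy and \eqref{H2} with $T=2^{j+1}$,
$$
\sup_t\bigl(\|Du_j(t,\cd)\|_2+\|Du_{j,+}(t,\cd)\|_2\bigr)\lesssim\e(1+j)^{-35}.
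$$
Thus $u_+=\sum_ju_{j,+}$ converges in the energy norm, and for $t\ge2$,
$$
\|D(u-u_+)(t,\cd)\|_2\lesssim\e\sum_{2^{j+1}>t}(1+j)^{-35}\lesssim\e\,\ell(t)^{-34}.
$$
For $t\le2$ the left side is $O(\e)$. This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976).

\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).

\bibitem{BB} J.-M. Bouclet and N. Burq, \emph{Sharp resolvent and time decay estimates for dispersive equations on asymptotically Euclidean backgrounds}, arXiv:1810.01711.

\bibitem{Ch} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{De} Y. Deng, \emph{Multispeed Klein-Gordon systems in dimension three}, Int. Math. Res. Not. (2018).

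\bibitem{Geo} V. Georgiev, \emph{Global solution of the system of wave and Klein-Gordon equations}, Math. Z. 203 (1990).

\bibitem{Ger} P. Germain, \emph{Global existence for coupled Klein-Gordon equations with different speeds}, Ann. Inst. Fourier 61 (2011).

\bibitem{GNW} Z. Guo, K. Nakanishi and S. Wang, \emph{Small energy scattering for the Klein-Gordon-Zakharov system with radial symmetry}, Math. Res. Lett. 21 (2014).

\bibitem{H} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.

\bibitem{IP} A. D. Ionescu and B. Pausader, \emph{Global solutions of quasilinear systems of Klein-Gordon equations in 3D}, J. Eur. Math. Soc. 16 (2014).

\bibitem{J} F. John, \emph{Blow-up for quasi-linear wave equations in three space dimensions}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{Ka} S. Katayama, \emph{Global existence for coupled systems of nonlinear wave and Klein-Gordon equations in three space dimensions}, Math. Z. 270 (2012).

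\bibitem{KSS1} M. Keel, H. F. Smith and C. D. Sogge, \emph{Global existence for a quasilinear wave equation outside of star-shaped domains}, J. Funct. Anal. 189 (2002).

\bibitem{KSS2} M. Keel, H. F. Smith and C. D. Sogge, \emph{Almost global existence for some semilinear wave equations}, J. Anal. Math. 87 (2002).

\bibitem{KSS3} M. Keel, H. F. Smith and C. D. Sogge, \emph{Almost global existence for quasilinear wave equations in three space dimensions}, J. Amer. Math. Soc. 17 (2004).

\bibitem{K1} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{K2} S. Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23 (1986).

\bibitem{KT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).

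\bibitem{LMP} P. D. Lax, C. S. Morawetz and R. S. Phillips, \emph{Exponential decay of solutions of the wave equation in the exterior of a star-shaped obstacle}, Comm. Pure Appl. Math. 16 (1963).

\bibitem{LM} P. G. LeFloch and Y. Ma, \emph{The hyperboloidal foliation method}, World Scientific, 2014.

\bibitem{LR} H. Lindblad and I. Rodnianski, \emph{Global existence for the Einstein vacuum equations in wave coordinates}, Comm. Math. Phys. 256 (2005).

\bibitem{MNS} J. Metcalfe, M. Nakamura and C. D. Sogge, \emph{Global existence of quasilinear, nonrelativistic wave equations satisfying the null condition}, Japan. J. Math. 31 (2005).

\bibitem{MS1} J. Metcalfe and C. D. Sogge, \emph{Hyperbolic trapped rays and global existence of quasilinear wave equations}, Invent. Math. 159 (2005).

\bibitem{MS2} J. Metcalfe and C. D. Sogge, \emph{Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods}, SIAM J. Math. Anal. 38 (2006).

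\bibitem{Mo} C. S. Morawetz, \emph{Time decay for the nonlinear Klein-Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968).

\bibitem{OTT} T. Ozawa, K. Tsutaya and Y. Tsutsumi, \emph{Well-posedness in energy space for the Cauchy problem of the Klein-Gordon-Zakharov equations with different propagation speeds in three space dimensions}, Math. Ann. 313 (1999).

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{ST} T. C. Sideris and S.-Y. Tu, \emph{Global existence for systems of nonlinear wave equations in 3D with multiple speeds}, SIAM J. Math. Anal. 33 (2001).

\bibitem{SS} H. F. Smith and C. D. Sogge, \emph{Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm. Partial Differential Equations 25 (2000).

\bibitem{St} J. Sterbenz, \emph{Angular regularity and Strichartz estimates for the wave equation}, with an appendix by I. Rodnianski, Int. Math. Res. Not. (2005).

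\bibitem{Y} K. Yokoyama, \emph{Global existence of classical solutions to systems of wave equations with critical nonlinearity in three space dimensions}, J. Math. Soc. Japan 52 (2000).

\end{thebibliography}

\end{document}
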